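\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\FA}{\mathrm{FA}}

\begin{document}

\title[Finite orbits for automorphism groups of free groups]{Finite orbits and vanishing of cohomology with $L^1$-coefficients for automorphism groups of free groups}
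\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $d$ and all sufficiently large $n$, every action of a finite index subgroup of $\Aut(F_n)$ or $\Out(F_n)$ on an acyclic simplicial complex of dimension at most $d$ has a finite orbit. In particular, all these subgroups have Farb's property $\FA_d$. The proof goes through a vanishing theorem: in any fixed range of positive degrees, and for large $n$, these groups have no cohomology with coefficients in isometric representations on $L^1$-spaces.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the contractible complexes on which automorphism groups of free groups can act. The best known one is the spine of Outer space.

\begin{theorem}[Culler--Vogtmann, \cite{CV86}]\label{thm:CV}
For $n\geq2$, the group $\Out(F_n)$ acts properly on a contractible simplicial complex of dimension $2n-3$.
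\end{theorem}

Free abelian subgroups force the dimension of a proper action to grow with $n$. They say nothing about actions with large stabilizers, which leads to the following question.

\begin{question}\label{ques}
Fix $d$ and let $n$ be large. Can $\Aut(F_n)$, $\Out(F_n)$, or a finite index subgroup of either, act on a contractible $d$-dimensional complex without a finite orbit?
\end{question}

Already the case of trees is hard. The group $\Aut(F_n)$ has Serre's property FA for $n\geq3$, see \cite{CV96}, but this property is not inherited by finite index subgroups. Indeed, $\Aut(F_3)$ virtually maps onto a non-abelian free group \cite{GL}. For $d=1$ the question was settled by the next theorem, as Kazhdan groups have property FA \cite{Wat}.

\begin{theorem}[Kaluba--Nowak--Ozawa, Kaluba--Kielak--Nowak, \cite{KNO,KKN}]\label{thm:T}
For $n\geq5$, the group $\Aut(F_n)$ has property (T).
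\end{theorem}

In higher dimensions, the closest earlier result assumes non-positive curvature.

\begin{theorem}[Bridson, \cite{Bri}]\label{thm:bridson}
If $n\geq 3m$, then $\Aut(F_n)$ fixes a point in every isometric action on a complete CAT(0) space of dimension less than $2m$.
\end{theorem}

Bridson's proof starts from the fixed point sets of finite subgroups and uses their convexity. It therefore applies neither to torsion-free subgroups of finite index nor to general contractible complexes. To our knowledge, Question~\ref{ques} was open for every $d\geq2$. We answer it in all dimensions. A complex is called \emph{$\R$-acyclic} if its reduced real homology vanishes.

\begin{theorem}\label{thm:orbit}
For every $d$ there is $n_d$ with the following property. Let $n\geq n_d$ and let $\Gamma$ be a finite index subgroup of $\Aut(F_n)$ or of $\Out(F_n)$. Then every simplicial action of $\Gamma$ on an $\R$-acyclic simplicial complex of dimension at most $d$ has a finite orbit.
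\end{theorem}

The complex need not be locally finite, the action need not be cocompact, and $n_d$ does not depend on the index. Farb \cite{Far} says that a group has property $\FA_d$ if it fixes a point whenever it acts cellularly on a CAT(0) complex of dimension at most $d$ with finitely many shapes of cells.

\begin{corollary}\label{cor:FA}
For $n\geq n_d$, every finite index subgroup of $\Aut(F_n)$ or $\Out(F_n)$ has property $\FA_d$.
\end{corollary}

Our proof uses ultraproducts and gives no explicit $n_d$. Thus the least dimension of an action as in Question~\ref{ques} tends to infinity with $n$, and it is at most $2n-3$ by Theorem~\ref{thm:CV}, but we do not determine its rate of growth.

We obtain the finite orbit from the following criterion, which its authors used to prove Farb's conjecture on lattices of higher rank.

\begin{theorem}[Bader--Bader--Bader--Sauer, {\cite[Theorem 6.3]{BBBS}}]\label{thm:criterion}
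Let a group $\Gamma$ act simplicially on a finite-dimensional $\R$-acyclic simplicial complex $X$, and let $\overline\Delta_i(X)$ be the space of real $\ell^1$-chains in degree $i$. If $H^i(\Gamma,\overline\Delta_i(X))=0$ for $1\leq i\leq\dim X$, then $\Gamma$ has a finite orbit in $X$.
\end{theorem}

In degree one, the required vanishing is a consequence of property (T).

\begin{theorem}[Bader--Gelander--Monod, \cite{BGM}]\label{thm:BGM}
If $\Gamma$ is a countable Kazhdan group, then $H^1(\Gamma,V)=0$ for every linear isometric action of $\Gamma$ on an $L^1$-space $V$.
\end{theorem}

Bader and Sauer \cite[\S2]{BS} proposed $\Aut(F_n)$ as a candidate for higher analogs of property (T). They pointed out that a fixed point property such as Bridson's would follow from vanishing with $L^1$-coefficients in higher degrees. Our main technical result establishes this vanishing in every fixed degree.

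\begin{theorem}\label{thm:vanishing}
For every $d$ there is $n_d$ with the following property. Let $n\geq n_d$ and let $\Gamma$ be a finite index subgroup of $\Aut(F_n)$ or of $\Out(F_n)$. Then
\[ H^i(\Gamma,V)=0\qquad\text{for }1\leq i\leq d \]
for every linear isometric action of $\Gamma$ on a real or complex $L^1$-space $V$.
\end{theorem}

For $\Gamma=\Aut(F_n)$ and $V=\R$ with the trivial action, this is a theorem of Galatius \cite{Gal}, which we use. Theorem~\ref{thm:vanishing} also has a quantitative consequence. Let $K_n$ be the spine of Auter space, the based version of the complex in Theorem~\ref{thm:CV}. Its finite quotients are real coboundary expanders in low degrees.

\begin{corollary}\label{cor:expansion}
For $n\geq n_d$ there is a constant $C$ such that, for every torsion-free finite index subgroup $\Gamma<\Aut(F_n)$, every $1\leq i\leq d$ and every real cellular $i$-cochain $f$ on $\Gamma\backslash K_n$, some coboundary $b$ satisfies $\|f-b\|_1\leq C\|df\|_1$.
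\end{corollary}

\subsection*{The structure of the paper}
We argue by induction on the degree, in three steps. Non-zero classes in arbitrarily large rank converge to a \emph{stable class} of $\bigcup_n\Aut(F_n)$. A stable class has a \emph{local cocycle}, whose values depend only weakly on letters that its arguments do not involve. Finally, a local cocycle is killed by \emph{commuting systems} of automorphisms.

The preliminaries are in \S\ref{sec:prelim}. The main point there is Lemma~\ref{lem:commute}, which transfers commutation of projections from $L^2$ to $L^1$. It requires exact commutation, and this is why we pass to limits.

The first step is carried out in \S\ref{sec:limit}, by a homological stability argument. In \S\ref{sec:reps} we study representations of the stable group. The other two steps, which form the core of the paper, are in \S\ref{sec:vanishing}. The geometry of graphs enters in \S\ref{subsec:spine}. The results stated above are deduced in \S\ref{sec:applications}.

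\section{Preliminaries}\label{sec:prelim}

We list the facts we need about $\Aut(F_n)$ in \S\ref{subsec:aut}, discuss $L^1$-spaces in \S\ref{subsec:L1}, and collect three cohomological lemmas in \S\ref{subsec:coh}. Vector spaces are real unless we say otherwise.

\subsection{Automorphism groups of free groups}\label{subsec:aut}
Fix a countably infinite set $\Sigma$ of numbered letters, and let $[n]$ be the set of the first $n$. For $U\subset\Sigma$, let $F_U$ be the free group on $U$. For finite $U$, let $G_U=\Aut(F_U)$, acting trivially on the other letters. For infinite $U$, let $G_U$ be the union of the $G_{U'}$ over the finite subsets $U'\subset U$. We write $G_n=G_{[n]}$ and call $G=G_\Sigma$ the \emph{stable group}. Note that $G_U\cap G_{U'}=G_{U\cap U'}$, and that $G_U$ and $G_{U'}$ commute if $U\cap U'=\emptyset$.

For a letter $s$ and a word $w$ not involving $s$, the automorphism $\rho_{s,w}$ sends $s$ to $sw$ and fixes the other letters. We denote by $\Fix(F')<G$ the pointwise stabilizer of a subgroup $F'<F_\Sigma$. We will use the following results.

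\begin{enumerate}
\item[(F1)] There is $c>0$ such that, for $n\geq7$, the Kazhdan constant of the index two subgroup $\SAut(F_n)$ with respect to the Nielsen transvections is at least $c/\sqrt n$ \cite{KKN}.
\item[(F2)] $H^q(G_n,\R)=0$ for $q\geq1$ and $n\geq2q+2$ \cite{Gal}.
\item[(F3)] Let $W_n$ be the semi-simplicial set whose $(p-1)$-simplices are the splittings $F_{[n]}=\langle y_1\rangle*\dots*\langle y_p\rangle*F'$, recorded as tuples $(y_1,\dots,y_p;F')$. The faces absorb one $y_i$ into $F'$. Then $W_n$ is $\lfloor(n-3)/2\rfloor$-connected, see \cite{HV} and \cite[\S5.2.1]{RWW}. Its set of $(p-1)$-simplices is $G_n/G_{[n]\setminus[p]}$.
\item[(F4)] The spine $K_n$ of Auter space is contractible, and $G_n$ acts on it cocompactly with finite stabilizers \cite{Hat,HV}. The group $G_n$ is virtually torsion-free and of type $FP_\infty(\R)$.
\item[(F5)] For finite $T$, the group $\Fix(F_T)$ is generated by $G_{\Sigma\setminus T}$ and the $\rho_{s,y}$ with $s\notin T$ and $y\in T$ \cite[Theorem 4.1]{Wad}. As $w\mapsto\rho_{s,w}$ is a homomorphism on $F_T$, we may let $y$ run over any basis of $F_T$ instead.
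\end{enumerate}

\subsection{\texorpdfstring{$L^1$}{L1}-modules}\label{subsec:L1}

\subsubsection{The associated Hilbert space}
An \emph{$L^1$-module} over a group is a space $V=L^1(\Omega)$, for an arbitrary measure space $\Omega$, with an action by positive linear isometries. Positivity costs nothing.

\begin{lemma}\label{lem:positive}
Let $\Gamma$ be countable. If $H^i(\Gamma,V)=0$ for all $L^1$-modules $V$, then the same holds for all linear isometric actions on real or complex $L^1$-spaces.
\end{lemma}

\begin{proof}
A cocycle takes values in a separable invariant closed sublattice, so we may assume that $\Omega$ is standard and $\sigma$-finite. By the Banach--Lamperti theorem, the action is a positive one twisted by a measurable cocycle into the compact group $Z$ of scalars of modulus one. It is thus a direct summand of the positive action on $L^1(\Omega\times Z)$ given by the skew product. Finally, a positive action on a complex $L^1$-space is a sum of two real ones.
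\end{proof}

To $V=L^1(\Omega)$ we associate $\cH=L^2(\Omega)$. The Mazur map $M\colon\cH\to V$, $M\xi=\xi|\xi|$, is a bijection, and $M^{\pm1}$ are uniformly continuous on bounded sets. We have
\[ \xi\eta=\varphi(M\xi,M\eta),\qquad \varphi(a,b)=\sgn(ab)\sqrt{|ab|}. \]
The function $\varphi$ is continuous and positively homogeneous, so applying it commutes with lattice isomorphisms and with ultraproducts. Hence the action on $V$, conjugated by $M$, preserves inner products. It is an orthogonal action on $\cH$ with $g(\xi\eta)=g\xi\cdot g\eta$; compare \cite[\S4]{BFGM}.

Fix a non-principal ultrafilter $\omega$. An ultraproduct $V_\omega$ of $L^1$-spaces $V_n$ is an $L^1$-space by Kakutani's theorem. By the same formula, its associated Hilbert space is the ultraproduct $\cH_\omega$ of the $\cH_n$.

For a group $\Lambda$ acting on $V$, let $P^\Lambda$ be the orthogonal projection onto $\cH^\Lambda$. If $\Lambda_n$ acts on $V_n$, then $\Lambda=\prod_n\Lambda_n$ acts on $V_\omega$, and $P^\Lambda$ is the ultraproduct of the $P^{\Lambda_n}$. This follows from $\|\xi-P^{\Lambda_n}\xi\|\leq\sup_{g\in\Lambda_n}\|\xi-g\xi\|$. Applying $M$, we see that $V_\omega^\Lambda$ is the ultraproduct of the $V_n^{\Lambda_n}$.

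\subsubsection{Canonical projections}
We recall the contractive projection onto $V^\Lambda$, which is a conditional expectation as in \cite{Dou}. Let $V(\Lambda)$ be the band generated by $V^\Lambda$. It is the closed span of the products $\xi\eta$ with $\xi\in\cH^\Lambda$ and $\eta\in\cH$. By the mean ergodic theorem, some net of convex combinations of elements of $\Lambda$ converges strongly to $P^\Lambda$ on $\cH$. On $V(\Lambda)$, this net then converges strongly to a contraction $E^\Lambda$ with
\begin{equation}\label{eq:E}
E^\Lambda(\xi\eta)=\xi\,P^\Lambda\eta\qquad(\xi\in\cH^\Lambda,\ \eta\in\cH).
\end{equation}
We extend $E^\Lambda$ by zero on the complementary band and call it the \emph{canonical projection} onto $V^\Lambda$. It preserves every $\Lambda$-invariant band, and $gE^\Lambda g^{-1}=E^{g\Lambda g^{-1}}$. In particular, it commutes with the normalizer of $\Lambda$.

\begin{lemma}\label{lem:commute}
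Let $V$ be an $L^1$-module over $\Lambda=\langle\Lambda_1,\Lambda_2\rangle$. If $P^{\Lambda_1}$ and $P^{\Lambda_2}$ commute, then $E^{\Lambda_1}E^{\Lambda_2}=E^{\Lambda_2}E^{\Lambda_1}=E^\Lambda$.
\end{lemma}

\begin{proof}
We have $P^{\Lambda_1}P^{\Lambda_2}=P^\Lambda$, so the identity holds on $V(\Lambda)$ by \eqref{eq:E}. Let $u$ be in the complementary band. Then so is $v=E^{\Lambda_2}u$, and hence $P^\Lambda\sqrt{|v|}=0$. For every $w\in V^{\Lambda_1}$ we get
\[ \langle\sqrt{|v|},\sqrt{|w|}\rangle=\langle P^{\Lambda_1}P^{\Lambda_2}\sqrt{|v|},\sqrt{|w|}\rangle=0. \]
Thus $v$ is disjoint from $V(\Lambda_1)$, and $E^{\Lambda_1}v=0=E^\Lambda u$. The other order is symmetric.
\end{proof}

\subsection{Cohomology and ultraproducts}\label{subsec:coh}
The next two lemmas are instances of a standard ultraproduct technique, see \cite[\S2]{BS}.

\begin{lemma}\label{lem:exact}
Let $X_n\to Y_n\to Z_n$ be complexes of Banach spaces with uniformly bounded maps. If their ultraproduct is exact, then they are exact for $\omega$-almost all $n$.
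\end{lemma}

\begin{proof}
By the open mapping theorem there is $C$ such that every cycle in the unit ball of $Y_\omega$ has a preimage of norm less than $C$. So for almost all $n$, every cycle in the unit ball of $Y_n$ is within $1/2$ of the image of an element of norm at most $C$. Iterate and sum the geometric series.
\end{proof}

Let $\Gamma$ be of type $FP_\infty(\R)$, and fix a resolution of $\R$ by finitely generated projective $\R\Gamma$-modules. The resulting cochain spaces with values in an $L^1$-module are Banach spaces, and their formation commutes with ultraproducts. We give cohomology the quotient seminorm.

\begin{lemma}\label{lem:uniform}
Assume that $H^i(\Gamma,V)=0$ for all $L^1$-modules $V$. Then there is $C$, independent of $V$, such that every $i$-cochain $f$ is within $C\|df\|$ of a coboundary. In particular, every $(i+1)$-coboundary $b$ has a primitive of norm at most $C\|b\|$, and $H^{i+1}(\Gamma,V)$ is Hausdorff.
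\end{lemma}

\begin{proof}
Otherwise there are cochains $f_n$, with values in modules $V_n$, at distance $1$ from the coboundaries, with $\|f_n\|\leq2$ and $\|df_n\|\to0$. They define a cocycle with values in $V_\omega$ which is not a coboundary.
\end{proof}

The following is what the proof of \cite[Proposition 2.24]{BBBS} shows.

\begin{lemma}\label{lem:centralizer}
Let $V$ be an $L^1$-module over $\Gamma\times\Lambda$ such that $H^q(\Gamma,V)$ is Hausdorff. If $x\in H^q(\Gamma,V)$ is $\Lambda$-invariant, then $E^\Lambda x=x$.
\end{lemma}

\begin{proof}
Use a finitely generated free resolution and $\ell^1$-sum norms. The space of $q$-coboundaries is closed, hence $L$-embedded by \cite[Lemma 2.20]{BBBS}. The cocycles representing $x$ form a translate of this space, on which $\Lambda$ acts isometrically with bounded orbits. By \cite[Theorem A]{BGM}, such an action has a fixed point. This is a representative with values in $V^\Lambda$.
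\end{proof}

\section{Passing from finite rank to the stable group}\label{sec:limit}

We will prove the following statement by induction on $q$.
\begin{itemize}
\item[$(\mathrm V_q)$] There is $n_q$ such that $H^i(G_n,V)=0$ for $1\leq i\leq q$, all $n\geq n_q$ and all $L^1$-modules $V$ over $G_n$.
\end{itemize}

Let $V$ be an $L^1$-module over $G$, and let $S\subset\Sigma$ be finite. We denote by $V_S$ and $\cH_S$ the fixed spaces of $G_{\Sigma\setminus S}$, and by $E_S$ and $P_S$ the canonical and the orthogonal projection onto them. One should think of $V_S$ as the vectors that depend only on the letters in $S$. Both projections commute with $G_S$.

\begin{definition}
Let $T\subset\Sigma$ be finite. A \emph{stable class of degree $q$ based at $T$} consists of an $L^1$-module $V$ over $G$ and classes $x_S\in H^q(G_S,V)$, for all finite $S\supset T$, which are compatible with restriction and satisfy $E_Sx_S=x_S$.
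\end{definition}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:limit}
Let $q\geq2$. Assume that $(\mathrm V_{q-1})$ holds and $(\mathrm V_q)$ fails. Then for every sufficiently large $m$ there is a stable class of degree $q$ based at $[m]$ with $x_{[m]}\neq0$.
\end{theorem}

\subsection{Angles between fixed spaces}

\begin{lemma}\label{lem:angle}
There is an absolute constant $C$ with the following property. Let $n\geq14$, and let $S,T\subset[n]$ have size at most $k\leq n/2$. Then in every orthogonal representation of $G_n$,
\[ \bigl\|P^{G_{[n]\setminus T}}P^{G_{[n]\setminus S}}-P^{G_{[n]\setminus(S\cap T)}}\bigr\|\leq Ck/\sqrt n. \]
\end{lemma}

\begin{proof}
Put $U=[n]\setminus(S\cap T)$. Let $\xi$ be a unit vector fixed by $G_{[n]\setminus S}$, and let $\xi'$ be the average of $\sigma\xi$ over the permutations $\sigma$ of $[n]\setminus T$. The vectors $\xi$ and $\xi'$ have the same images under $P^{G_{[n]\setminus T}}$ and under $P^{G_U}$. So it suffices to bound $\|\xi'-P^{G_U}\xi'\|$.

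Let $g\in G_U$ be a Nielsen transvection or the inversion of a letter. It involves at most two letters, and it fixes $\sigma\xi$ unless one of them lies in $\sigma(S\setminus T)$. This happens with probability at most $4k/n$, so $\|g\xi'-\xi'\|\leq8k/n$. By (F1), $\xi'$ is within $O(k/\sqrt n)$ of its projection to the $\SAut(F_U)$-invariants. An inversion moves this projection by at most $8k/n$, and the lemma follows.
\end{proof}

\subsection{Injectivity of restriction}
We now run Quillen's argument for homological stability.

\begin{proposition}\label{prop:injective}
Assume $(\mathrm V_{q-1})$. For all sufficiently large $n$, the restriction $H^q(G_n,V)\to H^q(G_{n-1},V)$ is injective for every $L^1$-module $V$ over $G_n$.
\end{proposition}

\begin{proof}
The augmented chain complex of $W_n$ gives a spectral sequence with
\[ E_1^{p,j}=H^j(G_{[n]\setminus[p]},V),\qquad p,j\geq0. \]
By (F3), it converges to zero in total degree $q$ when $n$ is large. Up to conjugation, $E_2^{0,q}$ is the kernel of the restriction. Its differentials land in $E_r^{r,q-r+1}$ for $2\leq r\leq q+1$. For $r\leq q$ these groups vanish by $(\mathrm V_{q-1})$. It remains to show that the row $j=0$ is exact at $p=q+1$ for all large $n$ and all $V$.

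By Lemma~\ref{lem:exact}, it suffices to prove exactness for any ultraproduct of such rows with $n\to\infty$. For finite $S$, let $V'_S\subset V_\omega$ be the fixed space of $\prod_nG_{[n]\setminus S}$, and let $E'_S$ be the canonical projection onto it. Lemmas~\ref{lem:angle} and~\ref{lem:commute} give $E'_SE'_T=E'_{S\cap T}$. The ultraproduct of the rows has differential
\[ \delta=\sum_{i=1}^{p+1}(-1)^i\sigma_i\colon V'_{[p]}\to V'_{[p+1]}, \]
where the permutation $\sigma_i$ maps $[p]$ monotonically onto $[p+1]$ without its $i$-th letter. Let $v\in V'_{[p]}$. Then $\sigma_{p+1}v=v$. For $i\leq p$ we have $[p]\cap\sigma_i[p]=\sigma_i[p-1]$, and so $E'_{[p]}\sigma_iv=\sigma_iE'_{[p-1]}v$. Therefore
\[ E'_{[p]}\delta v=\delta E'_{[p-1]}v+(-1)^{p+1}v, \]
which proves exactness.
\end{proof}

\subsection{Construction of a stable class}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Let $m\geq n_{q-1}$ be such that Proposition~\ref{prop:injective} holds for all $n>m$. For finite $S\supset[m]$, Lemma~\ref{lem:uniform} shows that $H^q(G_S,V)$ is a Banach space, and that bounded sequences of $q$-coboundaries have bounded primitives. Hence a bounded sequence of classes $y_n\in H^q(G_S,V_n)$ has a well defined limit in $H^q(G_S,V_\omega)$. The limit is zero if and only if $\lim_\omega\|y_n\|=0$, and taking limits commutes with restriction.

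For every $N\geq m$ there is $C_N$, independent of $V$, such that
\begin{equation}\label{eq:res}
\|y\|\leq C_N\,\|y|_{G_m}\|\qquad\text{for all }y\in H^q(G_N,V).
\end{equation}
Indeed, otherwise a limit of counterexamples would be a non-zero class whose restriction to $G_m$ is zero.

Since $(\mathrm V_q)$ fails, for infinitely many $n$ there is a non-zero class $y_n\in H^q(G_n,V_n)$. By injectivity we can scale it so that $\|y_n|_{G_m}\|=1$. The ultraproduct $V$ over these $n$ is an $L^1$-module over $G$. By \eqref{eq:res}, the classes $y_n|_{G_S}$ are bounded for every finite $S\supset[m]$. Their limits $x_S$ are compatible, and $x_{[m]}\neq0$.

The class $y_n|_{G_S}$ is invariant under $G_{[n]\setminus S}$, because it extends to $G_S\times G_{[n]\setminus S}$. By Lemma~\ref{lem:centralizer}, it is fixed by the contraction $E^{G_{[n]\setminus S}}$. So it has representatives, bounded in $n$, with $G_{[n]\setminus S}$-invariant values. Their limit has values in $V_S$, hence $E_Sx_S=x_S$.
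\end{proof}

\section{Representations of the stable group}\label{sec:reps}

Throughout this section, $V$ is an $L^1$-module over $G$ with associated Hilbert space $\cH$, and sets of letters are finite.

\subsection{Dependence on letters}
The first lemma uses the weak limit argument familiar from the theory of tame representations of the infinite symmetric group, see \cite{Ols}.

\begin{lemma}\label{lem:squares}
We have $P_SP_T=P_{S\cap T}$ and $E_SE_T=E_{S\cap T}$.
\end{lemma}

\begin{proof}
Let $\xi\in\cH_T$. Choose permutations $\sigma_k\in G_{\Sigma\setminus S}$ moving $T\setminus S$ off $[k]$, and a weak limit point $\xi'$ of $\sigma_k\xi$. Every element of $G_{\Sigma\setminus(S\cap T)}$ fixes $\sigma_k\xi$ for large $k$, so $\xi'\in\cH_{S\cap T}$. As $P_S\sigma_k\xi=P_S\xi$, we get $P_S\xi=P_S\xi'=\xi'$. This gives the first identity, and Lemma~\ref{lem:commute} gives the second.
\end{proof}

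\begin{lemma}\label{lem:R}
For $w\in F_S$, let $R_w$ be the orthogonal projection of $\cH_S$ onto the vectors fixed by all $\rho_{s,w}$ with $s\notin S$. For distinct letters $s_1,\dots,s_k\notin S$ and $w_1,\dots,w_k\in F_S$,
\[ P_S\,\rho_{s_1,w_1}\cdots\rho_{s_k,w_k}|_{\cH_S}=R_{w_1}\cdots R_{w_k}. \]
In particular, the projections $R_w$ commute.
\end{lemma}

\begin{proof}
The contraction $R'_w=P_S\rho_{s,w}|_{\cH_S}$ does not depend on $s\notin S$. For $\xi\in\cH_S$, the vector $\eta=\rho_{s_2,w_2}\cdots\rho_{s_k,w_k}\xi$ lies in $\cH_{S\cup\{s_2,\dots,s_k\}}$. By Lemma~\ref{lem:squares},
\[ P_S\rho_{s_1,w_1}\eta=P_S\rho_{s_1,w_1}P_{S\cup\{s_1\}}\eta=R'_{w_1}P_S\eta. \]
By induction, the formula holds with $R'$ in place of $R$.

The automorphism $\rho_{s,w}\rho_{s',w}$ fixes $s's^{-1}$, so it is conjugate to $\rho_{s,w}$ by an element of $G_{\{s,s'\}}$. Hence $(R'_w)^2=R'_w$, and a contractive idempotent is an orthogonal projection. Comparing norms, we see that $R'_w\xi=\xi$ if and only if $\rho_{s,w}\xi=\xi$. Thus $R'_w=R_w$.
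\end{proof}

\subsection{Two independence statements}

\begin{lemma}\label{lem:independence}
Let $T\subset C\subset S$ and put $\Pi=\Fix(F_T)$.
\begin{enumerate}
\item Let $\theta=\prod_l\rho_{s_l,y_l}$, where the $y_l$ form a basis of $F_T$ and the $s_l$ are distinct letters outside $C$. Then $E_T\theta V_C\subset V^\Pi$.
\item Let $\theta\in G_S$ be such that $F_S=F_C*\theta^{-1}(F_T)*F'$ for some subgroup $F'$. Then $E^\Pi\theta V_C\subset V^G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $\xi\in\cH_T$, Lemmas~\ref{lem:squares} and~\ref{lem:R} and (F5) give
\[ P_C\theta^{-1}\xi=P_T\theta^{-1}\xi=\prod_lR_{y_l}\xi=P^\Pi\xi. \]
As $\theta\in\Pi$, it follows that $(\theta P_C\theta^{-1})P_T=P^\Pi$. This operator is self-adjoint, so the two projections commute. By Lemma~\ref{lem:commute}, $E_T(\theta E_C\theta^{-1})$ is the canonical projection onto $V^\Pi$.

(2) Put $\Pi'=\theta^{-1}\Pi\theta=\Fix(\theta^{-1}F_T)$, so that $E^\Pi\theta=\theta E^{\Pi'}$. By Lemma~\ref{lem:commute}, it suffices to show that
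\[ \langle\xi,\eta\rangle=\langle P^G\xi,\eta\rangle\qquad\text{for }\xi\in\cH^{\Pi'},\ \eta\in\cH_C. \]
The closure $\cK$ of $\bigcup_n\cH^{\Fix(F_{[n]})}$ is $G$-invariant and contains $\xi$ and $P^G\xi$. Projecting $\eta$ to $\cK$, we may assume that $\eta\in\cH_C\cap\cK$.

Then $\eta$ is fixed by every $g\in\Fix(F_C)$. Indeed, for every $n$, some permutation in $G_{\Sigma\setminus C}$ conjugates $g$ into $\Fix(F_{[n]})$. Thus $\|g\eta-\eta\|\leq2\dist(\eta,\cH^{\Fix(F_{[n]})})$, which tends to $0$.

By assumption, some $g\in\Fix(F_C)$ maps $\theta^{-1}F_T$ onto $F_D$ for a set $D$ disjoint from $C$. Then $g\xi\in\cH_D$, and Lemma~\ref{lem:squares} gives $\langle\xi,\eta\rangle=\langle g\xi,\eta\rangle=\langle P^G\xi,\eta\rangle$.
\end{proof}

\subsection{Invariant vectors of finite rank subgroups}
A vector in $\cH_S$ that is fixed by $G_U$ may still depend on the letters in $U$. However, forgetting a large subset of $U$ is then almost the same as forgetting all of it.

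\begin{lemma}\label{lem:gap}
Let $A\subset U\subset S$, and let $\xi\in\cH_S$ be a unit vector fixed by $G_U$. Then
\[ \|P_{S\setminus A}\xi-P_{S\setminus U}\xi\|^2\leq2^{1-|A|}\,|U|. \]
\end{lemma}

\begin{proof}
Put $C=S\setminus A$. By Lemma~\ref{lem:squares}, $P_C-P_{S\setminus U}\leq\sum_{t\in U\setminus A}(P_C-P_{C\setminus\{t\}})$. Fix $t\in U\setminus A$, and consider the projection $R_t$ on $\cH_C$. Its image contains $\cH_{C\setminus\{t\}}$, so
\[ \cH_C\ominus\cH_{C\setminus\{t\}}=\cK_0\oplus\cK_1,\qquad\cK_0=\ker R_t,\quad\cK_1=R_t\cH_C\ominus\cH_{C\setminus\{t\}}. \]
We will find, for each of $\cK_0$ and $\cK_1$, a family of $2^{|A|}$ pairwise orthogonal $G_U$-translates. The projections of $\xi$ to these translates have equal norms. So the squared norm of each is at most $2^{-|A|}$, and the lemma follows.

For $Q\subset A$, put $\alpha_Q=\prod_{s\in Q}\rho_{s,t}$. If $Q\neq Q'$, then $P_C\alpha_{Q'}^{-1}\alpha_Q|_{\cH_C}=R_t$ by Lemma~\ref{lem:R}. Hence the spaces $\alpha_Q\cK_0$ are pairwise orthogonal.

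Let $w_Q$ be the product of the letters of $Q$ in increasing order, and put $\beta_Q=\rho_{t,w_Q}$. If $Q\neq Q'$, some letter occurs exactly once in $w_{Q'}^{-1}w_Q$, so this element is primitive in $F_A$. Thus $\beta_{Q'}^{-1}\beta_Q$ is $G_A$-conjugate to $\rho_{t,s}$ for a letter $s\in A$. Since $G_A$ fixes $\cH_C$ pointwise, it remains to show that $\rho_{t,s}\cK_1\perp\cK_1$.

The automorphisms $g\colon s\mapsto t^{-1}s$ and $g'\colon s\mapsto st^{-1}$ fix $\cK_1$ pointwise, because $g'=\rho_{s,t}^{-1}$ and $g$ is the conjugate of $\rho_{s,t}$ by the inversion of $s$. The product $\tau=g\rho_{t,s}g'$ sends $t\mapsto s$ and $s\mapsto t^{-1}$. For $\eta,\eta'\in\cK_1$ we have $\tau\eta\in\cH_{(C\setminus\{t\})\cup\{s\}}$, and so
\[ \langle\rho_{t,s}\eta,\eta'\rangle=\langle\tau\eta,\eta'\rangle=\langle P_{C\setminus\{t\}}\tau\eta,\eta'\rangle=0.\qedhere \]
\end{proof}

\section{Vanishing of stable classes}\label{sec:vanishing}

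In this section we prove the counterpart of Theorem~\ref{thm:limit}.

\begin{theorem}\label{thm:stable}
Let $q\geq2$ and assume $(\mathrm V_{q-1})$. If $(x_S)$ is a stable class of degree $q$ based at $T$, and $|T|\geq\max(n_{q-1},2q+2)$, then $x_T=0$.
\end{theorem}

We keep these assumptions throughout the section. We fix a torsion-free finite index subgroup $H<G_T$ and the set of \emph{colors} $I=\{0,\dots,q+1\}$. Let $B\supset T$ be finite. A \emph{block structure over $B$ of size $L$} is a finite set $S\supset B$ together with pairwise disjoint subsets $A_i,A_i'\subset S\setminus B$, for $i\in I$, each with $L$ letters.

The proof has three ingredients. The first is a good representative of the stable class.

\begin{proposition}\label{prop:local}
For every finite $B\supset T$ there are block structures over $B$ of arbitrarily large size for which $x_S$ is represented by a homogeneous cocycle $c\colon G_S^{q+1}\to V_S$ with
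\begin{equation}\label{eq:local}
c(g_0,\dots,g_q)\in V_{S\setminus A_i}+V_{S\setminus A'_i}\quad\text{whenever }i\in I\text{ and }g_0,\dots,g_q\in G_{S\setminus(A_i\cup A_i')}.
\end{equation}
\end{proposition}

We call such a cocycle \emph{local}. The second ingredient moves $H$ inside $G_S$ so that \eqref{eq:local} applies on every simplex.

\begin{definition}
A \emph{commuting system} for a block structure consists of a $q$-connected simplicial complex $Y$ with a free $H$-action, an $H$-invariant coloring $v\mapsto i(v)\in I$ of its vertices, and elements $\theta_v\in G_{B\cup A_{i(v)}\cup A'_{i(v)}}$. We require that $\theta_{hv}=h\theta_vh^{-1}$ for $h\in H$, and that adjacent vertices have different colors and commuting elements.
\end{definition}

\begin{proposition}\label{prop:move}
Assume that a block structure has a local cocycle and a commuting system. Let $E$ and $E'$ be bounded $G_T$-equivariant projections of $V$ such that
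\[ E\theta_v\bigl(V_{S\setminus A_{i(v)}}+V_{S\setminus A'_{i(v)}}\bigr)\subset E'V\qquad\text{for every vertex }v. \]
Then $Ex_T=E'Ex_T$.
\end{proposition}

The third ingredient is a commuting system to which Lemma~\ref{lem:independence}(2) applies.

\begin{proposition}\label{prop:spine}
There is a finite $B\supset T$ such that every block structure over $B$ of sufficiently large size has a commuting system with the following property. For every vertex $v$, and for both $C=S\setminus A_{i(v)}$ and $C=S\setminus A'_{i(v)}$, there is a splitting $F_S=F_C*\theta_v^{-1}(F_T)*F'$.
\end{proposition}

\begin{proof}[Proof of Propositions~\ref{prop:local}, \ref{prop:move} and~\ref{prop:spine} $\Rightarrow$ Theorem~\ref{thm:stable}]
Take $B$ from Proposition~\ref{prop:spine}, and a large block structure over $B$ that has a local cocycle. Put $\Pi=\Fix(F_T)$. As $G_T$ normalizes $\Pi$, the projections $E_T$, $E^\Pi$ and $E^G$ are $G_T$-equivariant.

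Choose distinct letters $s_{y,i}\in A_i$ and $s'_{y,i}\in A'_i$ for $y\in T$. The join of $q+2$ copies of the discrete set $H$ is $q$-connected and has vertex set $H\times I$. It carries the commuting system
\[ \theta_{(h,i)}=\prod_{y\in T}\rho_{s_{y,i},h(y)}\cdot\prod_{y\in T}\rho_{s'_{y,i},h(y)}. \]
The two factors commute. The second preserves $V_{S\setminus A_i}$ and the first preserves $V_{S\setminus A'_i}$. By Lemma~\ref{lem:independence}(1), Proposition~\ref{prop:move} applies with $E=E_T$ and $E'=E^\Pi$. As $E_Tx_T=x_T$, we get $x_T=E^\Pi x_T$.

Now use the system of Proposition~\ref{prop:spine}. By Lemma~\ref{lem:independence}(2), Proposition~\ref{prop:move} applies with $E=E^\Pi$ and $E'=E^G$. Hence $x_T=E^Gx_T$. So $x_T$ comes from $H^q(G_T,V^G)=H^q(G_T,\R)\otimes V^G$, which is zero by (F2).
\end{proof}

The three propositions are proved in the next three subsections.

\subsection{Existence of local cocycles}\label{subsec:local}
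For every large $L$, choose a block structure over $B$ of size $L$ with $|S|=L^3$. We suppress the dependence on $L$. For $J\subset I$, put
\[ A_J=\bigcup_{i\in J}A_i,\qquad\Gamma_J=G_{S\setminus A_J},\qquad M_J=V_S\Big/\sum_{i\in J}V_{S\setminus A_i}. \]
The projections $E_S$ and $E_{S\setminus A_i}$, for $i\in J$, commute with each other and with $\Gamma_J$. Hence $M_J$ is isomorphic to a direct summand of the $\Gamma_J$-module $V$. Using $(\mathrm V_{q-1})$ and $T\subset S\setminus A_J$, we obtain
\begin{equation}\label{eq:M}
H^j(\Gamma_J,M_J)=0\quad(0<j<q),\qquad M_J^{\Gamma_J}=V_S^{\Gamma_J}\Big/\sum_{i\in J}V_{S\setminus A_i}^{\Gamma_J}.
\end{equation}

Let $C^j$ denote inhomogeneous cochains. We form the double complex
\[ D^{r,j}=\bigoplus_{|J|=r}C^j(\Gamma_J,M_J),\qquad r,j\geq0. \]
Its commuting differentials are the group coboundary $d$ and the \v Cech differential $\delta$, the alternating sum of the natural maps for $J\subset J\cup\{i\}$. By \eqref{eq:M}, the obstruction to locality will lie in the row of invariants. We study this row first.

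\subsubsection{The row of invariants}
Note that $V_{A_J}\subset V_S^{\Gamma_J}$, and that $V_{A_J}\subset V_{S\setminus A_i}$ for $i\notin J$. So we have a complex
\begin{equation}\label{eq:row}
\bigoplus_{|J|=q}M_J^{\Gamma_J}\oplus\bigoplus_{|J|=q+1}V_{A_J}\longrightarrow\bigoplus_{|J|=q+1}M_J^{\Gamma_J}\overset{\delta}{\longrightarrow}M_I^{\Gamma_I},
\end{equation}
whose first map is the sum of $\delta$ and the quotient maps.

\begin{lemma}\label{lem:row}
The complex \eqref{eq:row} is exact for $\omega$-almost all $L$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:exact}, we may pass to the ultraproduct over $L$. In the ultrapower $V_\omega$, let $U_J$ be the ultraproduct of the spaces $V_S^{\Gamma_J}$, and let $N_i$ be that of the spaces $V_{S\setminus A_i}$. These are fixed spaces of groups of positive isometries. The commuting projections $E_{S\setminus A_i}$ decompose any element of the sum in \eqref{eq:M} into terms of comparable norm. So the ultraproduct of the spaces $M_J^{\Gamma_J}$ is
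\[ U_J\Big/\sum_{i\in J}(U_J\cap N_i). \]

We claim that the orthogonal projections corresponding to the $U_J$ and the $N_i$ all commute. For $N_i$ and $N_{i'}$ this is Lemma~\ref{lem:squares}. For $U_J$ and $N_i$ with $i\in J$, it holds because $\Gamma_J$ commutes with $P_{S\setminus A_i}$. For $U_J$ and $U_{J'}$, apply Lemma~\ref{lem:angle} to the action of $G_S$ on $\cH_S$. The error is $O(L/L^{3/2})$, so the projections commute in the limit and
\begin{equation}\label{eq:UU}
U_J\cap U_{J'}=U_{J\cap J'}.
\end{equation}
For $U_J$ and $N_i$ with $i\notin J$, Lemma~\ref{lem:gap} gives $\|P_{S\setminus A_i}P^{\Gamma_J}P_S-P_{A_J}\|^2\leq2^{1-L}L^3$. Again the projections commute in the limit, and
\begin{equation}\label{eq:UN}
U_J\cap N_i\ \text{ is the ultraproduct of the spaces }V_{A_J}\qquad(i\notin J).
\end{equation}

By Lemma~\ref{lem:commute}, the canonical projections onto the $U_J$ and the $N_i$ commute as well. So $V_\omega$ is the direct sum of their joint eigenspaces, and the ultraproduct of the row of invariants splits accordingly.

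Let $Z\neq0$ be a joint eigenspace contained in some $U_J$. By \eqref{eq:UU}, there is $J_0$ such that $Z\subset U_J$ if and only if $J\supset J_0$. Put $J_1=\{i\mid Z\not\subset N_i\}$. The summand of the row belonging to $Z$ has one copy of $Z$ for each $J$ with $J_0\subset J\subset J_1$. It is zero if $J_0\not\subset J_1$. If $J_0\subsetneq J_1$, it is the shifted augmented cochain complex of a non-empty simplex, and hence acyclic. So it has cohomology in degree $q+1$ only if $J_0=J_1$ and $|J_0|=q+1$. In that case $Z\subset U_{J_0}\cap N_i$ for the remaining color $i$. By \eqref{eq:UN}, this copy of $Z$ is in the image of the first map of \eqref{eq:row}.
\end{proof}

\subsubsection{Conclusion of the proof}
The blocks $A'_i$ serve to kill the terms $V_{A_J}$ in \eqref{eq:row}.

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Fix a large $L$ for which \eqref{eq:row} is exact. Since $E_Sx_S=x_S$, the class $x_S$ has a representative $b_0\in D^{0,q}$. Its restriction to $G_{S\setminus A_i}$ represents $x_{S\setminus A_i}=E_{S\setminus A_i}x_{S\setminus A_i}$, and so becomes a coboundary in $M_{\{i\}}$. Thus $\delta b_0=db_1$ for some $b_1\in D^{1,q-1}$. Continuing with \eqref{eq:M}, we find
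\[ b_r\in D^{r,q-r}\quad\text{with}\quad db_r=\delta b_{r-1}\qquad(1\leq r\leq q). \]
The element $\delta b_q$ is a cycle in the middle term of \eqref{eq:row}. After changing $b_q$ by invariants, we may assume that each component of $\delta b_q$ comes from $V_{A_J}$.

Define a double complex $D'$ in the same way as $D$, using
\[ \Gamma'_J=G_{S\setminus(A_J\cup A'_J)},\qquad M'_J=V_S\Big/\sum_{i\in J}(V_{S\setminus A_i}+V_{S\setminus A'_i}). \]
There is a natural map $D\to D'$, which is the identity for $r=0$. We regard the $b_r$ as elements of $D'$. As $V_{A_J}\subset V_{S\setminus A'_i}$ for all $i$, we now have $\delta b_q=0$.

The rows of $D'$ are $\delta$-exact at every $r\geq1$. To see this, consider the values of cochains at a fixed tuple $g\in G_S^j$. The tuple lies in $(\Gamma'_J)^j$ if and only if $J$ is contained in the set $I_g=\{i\mid g\in(\Gamma'_{\{i\}})^j\}$. So the row is the product over $g$ of the complexes $\bigoplus_{J\subset I_g}M'_J$. The subspaces $V_{S\setminus A_i}+V_{S\setminus A'_i}$ are the kernels of the commuting projections $(1-E_{S\setminus A_i})(1-E_{S\setminus A'_i})$ of $V_S$. On each joint eigenspace, the complex is the augmented cochain complex of a possibly empty simplex. It is therefore exact for $r\geq1$.

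Suppose that $\delta b_r=0$ for some $r\geq1$. Write $b_r=\delta e$ and replace $b_{r-1}$ by $b_{r-1}-de$. This leaves $db_{r-1}$ unchanged and makes $\delta b_{r-1}$ zero. Descending from $r=q$, we end with a representative $b_0$ of $x_S$ such that $\delta b_0=0$ in $D'$. Since $V_{S\setminus A_i}+V_{S\setminus A'_i}$ is $\Gamma'_{\{i\}}$-invariant, the corresponding homogeneous cocycle satisfies \eqref{eq:local}.
\end{proof}

\subsection{Moving a local cocycle}

\begin{proof}[Proof of Proposition~\ref{prop:move}]
The group $H$ acts freely on the set of simplices of $Y$, so there is an equivariant map $f$ from this set to $H$. For a simplex $\tau$, put
\[ \theta_\tau=\prod_{v\in\tau}\theta_v,\qquad\Phi(\tau)=\theta_\tau f(\tau)\in G_S. \]
The product is well defined because its factors commute, and $\Phi(h\tau)=h\Phi(\tau)$ for $h\in H$.

As $Y$ is $q$-connected, the equivariant cochains on its barycentric subdivision compute $H^q(H,\cdot)$. The map $\Phi$ induces an $H$-equivariant chain map from this subdivision to the homogeneous bar resolution of $G_S$. Hence $x_T|_H$ is represented by the cocycle
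\[ (\tau_0\subset\dots\subset\tau_q)\longmapsto c\bigl(\Phi(\tau_0),\dots,\Phi(\tau_q)\bigr), \]
where $c$ is the local cocycle.

Given a flag, pick a vertex $v\in\tau_0$ and let $i$ be its color. Then $\Phi(\tau_r)=\theta_vg_r$, where $g_r=\theta_{\tau_r\setminus\{v\}}f(\tau_r)$. No other vertex of $\tau_r$ has color $i$, so $g_r\in G_{S\setminus(A_i\cup A'_i)}$. By \eqref{eq:local}, the value on this flag is
\[ \theta_v\,c(g_0,\dots,g_q)\in\theta_v(V_{S\setminus A_i}+V_{S\setminus A'_i}). \]
So $(1-E')E$ annihilates the cocycle. The proposition follows, since restriction to a finite index subgroup is injective on cohomology with coefficients in a real vector space.
\end{proof}

\subsection{A commuting system from the spine}\label{subsec:spine}
It remains to prove Proposition~\ref{prop:spine}. The automorphism $\theta_v^{-1}$ will insert new letters into every edge of a marked graph. Insertions at different points commute, provided each point is joined to the base point by an arc of its own. The poset constructed below keeps track of the endpoints of the arcs that are not in use.

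\subsubsection{A contractible poset}
Let $K$ be the poset underlying the spine of Auter space for $F_T$. We view its elements, which are marked based graphs, as free cocompact $F_T$-trees $X$ with a base vertex $o$ and edges of length one. We have $X<X'$ if $X$ is obtained from $X'$ by collapsing some orbits of edges. The collapse map is then unique. The group $G_T$ acts by twisting the action of $F_T$, and $H$ acts freely by (F4).

Let $c(X)$ be the number of orbits of edges of $X$. Choose oriented representatives $e_{X,1},\dots,e_{X,c(X)}$ of these orbits, $H$-equivariantly in $X$. Consider the finite set of \emph{labels}
\[ \cL=\{(c,l,i)\mid 1\leq l\leq c\leq\max_Xc(X),\ i\in I\}. \]
We call $i$ the color of the label $(c,l,i)$. Fix distinct numbers $\epsilon_j\in(0,1/2)$ for $j\in\cL$.

Let $\sigma$ be a non-empty chain in $K$, with largest element $X_\sigma$. Let $\cL_\sigma$ be the set of labels $j=(c(X),l,i)$ with $X\in\sigma$. Such a label determines $X\in\sigma$, and $e_{X,l}$ lifts to a unique oriented edge of $X_\sigma$. Let $p_j$ be the point of this edge at distance $\epsilon_j$ from its origin. The $F_T$-orbits of the points $p_j$ are disjoint.

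Let $Z_\sigma$ be the tree dual to the union of these orbits. Its vertices are the complementary components, and its base vertex $o$ is the component of $o$. It has one orbit of oriented edges for each $j\in\cL_\sigma$, represented by the edge $z_j$ dual to $p_j$. The points of any one color cut every edge of $X_\sigma$. So $F_T$ acts freely on $Z_\sigma$, and it still acts freely after we collapse the edges of all colors but one. In other words,
\begin{equation}\label{eq:forest}
\text{for each $i\in I$, the edges of $F_T\backslash Z_\sigma$ whose color is not $i$ form a forest.}
\end{equation}
For $\tau\subset\sigma$, collapsing the edges with labels outside $\cL_\tau$ gives a map $Z_\sigma\to Z_\tau$.

Let $\cP$ be the set of pairs $(\sigma,\pi)$, where $\pi=(\pi_k)_{k\in\cL}$ is a tuple of vertices and closed edges of $Z_\sigma$ such that $\pi_j$ is the origin of $z_j$ for all $j\in\cL_\sigma$. We put $(\tau,\pi')\leq(\sigma,\pi)$ if $\tau\subset\sigma$ and each $\pi'_k$ is contained in the image of $\pi_k$ in $Z_\tau$. The group $H$ acts freely on the poset $\cP$.

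\begin{lemma}\label{lem:contractible}
The poset $\cP$ is contractible.
\end{lemma}

\begin{proof}
Project $\cP$ to the poset of non-empty chains in $K$, which is contractible by (F4). The fiber over $\tau$ is a product of face posets of trees, so it is contractible. On the subposet where $\sigma\supset\tau$, the map $(\sigma,\pi)\mapsto(\tau,\text{image of }\pi)$ is an order-preserving retraction onto this fiber, and it lies below the identity. So this subposet is contractible too. Quillen's fiber lemma \cite[Proposition 1.6]{Qui} shows that the projection is a homotopy equivalence.
\end{proof}

\subsubsection{Insertion automorphisms}
Let $B$ consist of $T$ and new letters $t_k$, for $k\in\cL$. Consider a block structure over $B$ of size at least $|\cL|$. For each label $j$, of color $i$, choose $s_j\in A_i$ and $s'_j\in A'_i$ so that all these letters are distinct. Put $u_j=s_js'_j$.

Call $(\sigma,\pi)\in\cP$ \emph{sharp} if every $\pi_k$ is a vertex. For a sharp pair, we build a graph $\Delta(\sigma,\pi)$ from $F_T\backslash Z_\sigma$ as follows. For each $k\in\cL$, attach an arc $\alpha_k$ from the image of $\pi_k$ to the base point. For each letter of $S\setminus B$, attach a loop at the base point.

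We identify the fundamental group of this graph with $F_S$. On $F_T$ we use the marking. The letter $t_k$ is the image of the path from $o$ to $\pi_k$, followed by $\alpha_k$. The other letters are the attached loops.

Write $\bar z_j$ for the image of $z_j$. For $j\in\cL_\sigma$, let $\lambda_j(\sigma,\pi)$ be the automorphism of $F_S$ induced by the map which sends
\[ \bar z_j\longmapsto\alpha_j\,u_j\,\alpha_j^{-1}\,\bar z_j \]
and fixes all vertices and all other edges. It is invertible, as we can replace $u_j$ by $u_j^{-1}$, and it lies in $G_{B\cup\{s_j,s'_j\}}$. Acting by $h\in H$ on $(\sigma,\pi)$ leaves the graph unchanged and composes the identification with $h$. So it conjugates $\lambda_j(\sigma,\pi)$ by $h$.

For any $(\sigma,\pi)\in\cP$, let $\pi^0$ be obtained from $\pi$ by replacing each edge by its origin.

\begin{lemma}\label{lem:abelian}
Fix $(\sigma,\pi)\in\cP$. The automorphisms $\lambda_j(\tau,\pi')$, for sharp $(\tau,\pi')\leq(\sigma,\pi)$ and $j\in\cL_\tau$, commute with each other.
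\end{lemma}

\begin{proof}
There is a sharp $(\sigma,\pi'')\leq(\sigma,\pi)$ such that $\pi''$ maps to $\pi'$. The forest collapse $\Delta(\sigma,\pi'')\to\Delta(\tau,\pi')$ respects the identifications with $F_S$ and intertwines the maps defining $\lambda_j$. Hence $\lambda_j(\tau,\pi')=\lambda_j(\sigma,\pi'')$, and we only need to consider $\tau=\sigma$.

We compute in the fundamental groupoid of $\Delta(\sigma,\pi^0)$ on its vertex set. If $\pi_k$ is an edge over $\bar z_j$ and $\pi'_k$ is its terminus, then the $k$-th arc of $\Delta(\sigma,\pi')$ corresponds to the path $\bar z_j^{-1}\alpha_k$. All other edges correspond to themselves. This identifies the two groupoids compatibly with $F_S$.

Now change the free generators of the groupoid. Replace each $\bar z_j$ by $f_j=\alpha_j^{-1}\bar z_j$. Whenever $\pi_k$ is an edge over $\bar z_j$, replace $\alpha_k$ by $f_{j,k}=\alpha_j^{-1}\alpha_k$. Note that such a $k$ is not in $\cL_\sigma$. The automorphism $\lambda_j(\sigma,\pi')$ sends $f_j$ to $u_jf_j$. It sends $f_{j,k}$ to $u_jf_{j,k}$ if $\pi'_k$ is the terminus of $\pi_k$. It fixes all other generators, including the attached loops. Automorphisms of this form commute.
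\end{proof}

\subsubsection{Conclusion of the proof}

\begin{proof}[Proof of Proposition~\ref{prop:spine}]
Let $Y$ be the barycentric subdivision of the $(q+1)$-skeleton of the order complex of $\cP$. It is $q$-connected by Lemma~\ref{lem:contractible}. A vertex $v$ of $Y$ is a chain in $\cP$ with $i+1$ elements for some $i\in I$, and we give it the color $i$. If $(\sigma,\pi)$ is the largest element of $v$, we put
\[ \theta_v^{-1}=\prod_{j\in\cL_\sigma\text{ of color }i}\lambda_j(\sigma,\pi^0). \]
This assignment is $H$-equivariant. Adjacent vertices are nested chains, so they have different colors. Their automorphisms commute by Lemma~\ref{lem:abelian}, applied to the largest element of the longer chain. Thus we have a commuting system.

By \eqref{eq:forest}, some maximal tree in $F_T\backslash Z_\sigma$ contains all edges whose color is not $i$. Let $\bar z_{j_1},\dots,\bar z_{j_m}$ be the edges outside this tree, and let $y_1,\dots,y_m$ be the corresponding basis of $F_T$. The automorphism $\theta_v^{-1}$ inserts $u_j^{\pm1}$ each time a loop crosses an edge $\bar z_j$ of color $i$. So $\theta_v^{-1}(y_r)$ is a word in $S$ that contains $s_{j_r}$ exactly once and contains no $s_{j_{r'}}$ with $r'\neq r$.

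Replacing each letter $s_{j_r}\in A_i$ by $\theta_v^{-1}(y_r)$ therefore gives a basis of $F_S$. This is the required splitting for $C=S\setminus A_i$. The same argument with the letters $s'_{j_r}$ gives it for $C=S\setminus A'_i$.
\end{proof}

\section{Cohomological and geometric applications}\label{sec:applications}

We can now prove the results of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
Statement $(\mathrm V_1)$ holds by Theorems~\ref{thm:T} and~\ref{thm:BGM}. For $q\geq2$, Theorems~\ref{thm:limit} and~\ref{thm:stable} show that $(\mathrm V_{q-1})$ implies $(\mathrm V_q)$. With Lemma~\ref{lem:positive}, this proves the theorem for $\Gamma=\Aut(F_n)$.

For $n\geq2$ and every $\mathbb Q[\Out(F_n)]$-module $V$, the inflation $H^i(\Out(F_n),V)\to H^i(\Aut(F_n),V)$ is injective \cite[Lemma 5.7]{RW}. This gives the case $\Gamma=\Out(F_n)$.

The module induced from a finite index subgroup is a finite $\ell^1$-sum of copies of $V$. It is again an $L^1$-space with an isometric action, so Shapiro's lemma gives the general case with the same $n_d$.
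\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orbit} and Corollary~\ref{cor:FA}]
The spaces $\overline\Delta_i(X)$ are $L^1$-spaces on which $\Gamma$ acts by linear isometries. By Theorem~\ref{thm:vanishing}, the hypothesis of Theorem~\ref{thm:criterion} holds, and there is a finite orbit.

A CAT(0) complex with finitely many shapes is complete and contractible. After barycentric subdivision we obtain a finite orbit, and its circumcenter is fixed by $\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:expansion}]
By (F4), the real chain complex of $K_n$ is a resolution of $\R$ by finitely generated projective $\R G_n$-modules. The associated cochain complex with values in $\ell^1(G_n/\Gamma)$ is the cellular cochain complex of $\Gamma\backslash K_n$. Its norm agrees with the $\ell^1$-norm up to factors depending only on the orders of the cell stabilizers in $G_n$. The claim follows from Theorem~\ref{thm:vanishing} and Lemma~\ref{lem:uniform}.
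\end{proof}

\end{document}
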